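\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}

\title{A Faber--Krahn inequality for the Lam\'e system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study whether the ball minimizes the first Dirichlet eigenvalue of the Lam\'e system among open sets of given volume. In the plane, we prove that there is a threshold $\hat\nu$, with $0.41<\hat\nu<0.494$, such that the disk is a minimizer if and only if the Poisson ratio satisfies $\nu\ge\hat\nu$. For $\nu>\hat\nu$ it is the only minimizer. This proves a conjecture of Henrot, Lemenant and Privat, with no assumption on the regularity or the topology of the competitors. In dimension $N\ge3$, we show that the ball is never a minimizer.
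\end{abstract}

\tableofcontents

\section{Introduction}

By the theorem of Faber and Krahn, balls have the lowest first Dirichlet eigenvalue of the Laplacian among sets of given volume. The usual proof relies on symmetrization, which is not available for systems, and the conclusion itself may then fail. For the Stokes operator, Henrot, Mazari-Fouquer and Privat \cite{HMP} showed that the ball is not optimal in $\R^3$, whereas the disk is a local minimizer in $\R^2$. Lipschitz regularity of the eigenfunctions on optimal sets was obtained for this problem by De Philippis, Hirsch and Nahon \cite{DHN}.

On a simply connected planar domain, the Stokes problem is equivalent to the buckling problem for a clamped plate. The optimality of the disk for buckling, conjectured by P\'olya and Szeg\H{o}, has been settled very recently. A proof by calibration was announced by Tang and Zhang \cite{TZ}, and Dai, Sun and Zhang \cite{DSZ} carried out this method in dimensions $2$ to $47$.

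This article is concerned with linear elasticity. For an open set $\Omega\subset\R^N$ of finite measure, and Lam\'e coefficients with $\mu>0$ and $\lambda+\mu>0$, let
\[
\Lambda(\Omega):=\min_{u\in H^1_0(\Omega)^N\setminus\{0\}}
\frac{\mu\int_\Omega|\nabla u|^2+(\lambda+\mu)\int_\Omega(\dv u)^2}{\int_\Omega|u|^2}.
\]
We consider the problem
\begin{equation}\label{pb}
\boxed{\inf\big\{|\Omega|^{2/N}\Lambda(\Omega),\ \Omega\subset\R^N\text{ open},\ 0<|\Omega|<\infty\big\}.}
\end{equation}
Its solutions depend only on the Poisson coefficient $\nu<1/2$, through the number
\[
a:=\frac{\lambda+\mu}{\mu}=\frac1{1-2\nu}.
\]

Problem \eqref{pb} was studied by Henrot, Lemenant and Privat \cite{HLP}. They obtained a quasi-open minimizer, which is open when $N=2,3$. In the plane, they proved that the disk is not a minimizer for $\nu\le0.4$, although it is a local minimizer in a weak sense for $\nu>0.349\ldots$ Their numerical experiments produced no domain better than the disk for $\nu\ge0.41$, and they conjectured in \cite[Section 7.1]{HLP} that the disk is the global minimizer above some threshold smaller than $1/2$. To our knowledge, the minimizer had not been identified for any value of $\nu$. Our main result proves this conjecture with explicit bounds. We denote by $j_{\alpha,1}$ the first positive zero of the Bessel function $J_\alpha$.

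\begin{theorem}\label{main}
Let $N=2$. There is a number $\hat\nu$ with
\[
0.41<\hat\nu\le\frac{79}{160}=0.49375
\]
such that the following holds.
\begin{enumerate}
\item If $\nu\ge\hat\nu$, every open set $\Omega\subset\R^2$ of finite measure satisfies
\[
|\Omega|\,\Lambda(\Omega)\ge\pi\mu\,j_{1,1}^2,
\]
with equality for disks. If $\nu>\hat\nu$, equality forces $\Omega$ to be a disk, up to a set of measure zero.
\item If $\nu<\hat\nu$, the disk is not a minimizer of \eqref{pb}.
\end{enumerate}
\end{theorem}

The Lam\'e eigenvalue is bounded from \emph{above} by $\mu$ times the Stokes eigenvalue, so Theorem \ref{main} does not follow from the buckling inequality. Our proof splits an eigenfunction into a divergence-free part and a gradient part. After some preliminaries in Section \ref{sec:prelim}, we estimate the first part in Section \ref{sec:stokes}. For a measurable set $\Omega\subset\R^2$, let
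\[
\cP(\Omega):=\{\psi\in H^1(\R^2):\ \nabla\psi=0\text{ a.e. outside }\Omega\}.
\]
These functions may take nonzero constant values in the holes of $\Omega$. We write $\nabla^\perp=(-\partial_2,\partial_1)$.

\begin{theorem}\label{leray}
Let $\Omega\subset\R^2$ be measurable, with $0<|\Omega|<\infty$. If $u\in H^1(\R^2)^2$ vanishes a.e. outside $\Omega$ and $\psi\in\cP(\Omega)$, then
\[
\Big(\int u\cdot\nabla^\perp\psi\Big)^2\le\frac{|\Omega|}{\pi j_{1,1}^2}\int|\nabla u|^2\int|\nabla\psi|^2 .
\]
If equality holds with $u\ne0$ and $\psi\ne0$, then $\Omega$ is a disk up to a set of measure zero.
\end{theorem}

The case $u=\nabla^\perp\psi$ with $\psi\in H^2_0(\Omega)$ is the planar buckling inequality of \cite{TZ,DSZ}. We use the nonlinear transform and the two divergence corrections of Tang and Zhang, as they are presented in \cite{DSZ}. The new points are that $u$ and $\psi$ are independent, which requires a stronger positivity property (Lemma \ref{metric}), and that the holes of $\Omega$ are not counted in the area. The proof is given in full.

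The gradient part is estimated in Section \ref{sec:almost}. It is controlled by $\dv u$ through a Poincar\'e constant, which may be arbitrarily large for a general domain. We show that an almost optimal domain has no long neck, so that this constant is effectively of order $\sqrt a$. Since $\dv u$ has weight $a$ in the energy, this suffices for $a=80$. Neither the existence nor the regularity of a minimizer is needed.

In Section \ref{sec:disk}, we complete the proof of Theorem \ref{main} with an explicit ellipse and a first order argument. The latter also settles the question in higher dimensions.

\begin{theorem}\label{ball}
If $N\ge3$, the ball is not a minimizer of \eqref{pb} for any value of $\nu$, even among its small smooth deformations.
\end{theorem}

\section{Elementary comparisons}\label{sec:prelim}

Throughout the paper, $\|\cdot\|$ is the $L^2$ norm, $\B$ is the unit ball, and
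\[
j:=j_{0,1}=2.40482555\ldots,\qquad k:=j_{1,1}=3.83170597\ldots
\]
We normalize $\mu=1$, set $E_a(u):=\|\nabla u\|^2+a\|\dv u\|^2$, and write $\Lambda_a(\Omega)$ for the eigenvalue.

\subsection{Dependence on the Poisson coefficient}

The field $r^{-N/2}J_{N/2}(j_{N/2,1}r)\,(-x_2,x_1,0,\dots,0)$, where $r=|x|$, is divergence-free. Its components are Dirichlet eigenfunctions of $\B$ for the second eigenvalue $j_{N/2,1}^2$. It is therefore a Lam\'e eigenfunction for every $a$, which we call the \emph{rotational mode}, and
\begin{equation}\label{rot}
\Lambda_a(\B)\le j_{N/2,1}^2 .
\end{equation}

For $N=2$, let $I(a)$ be the infimum in \eqref{pb}. It is an infimum of nondecreasing affine functions of $a$. Hence $I$ is nondecreasing, concave and continuous on $(0,\infty)$, and $I(a)\le\pi k^2$ by \eqref{rot}. By density of test functions, and since the eigenvalue of a finite disjoint union is that of one component, the infimum may be restricted to smooth bounded connected domains.

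\subsection{Comparison with the Dirichlet eigenvalue of the disk}

The Faber--Krahn inequality remains true in $\cP(\Omega)$. We check this by a classical level set argument.

\begin{lemma}\label{FK}
Let $\Omega\subset\R^2$ be measurable with $0<|\Omega|<\infty$, and let $v\in\cP(\Omega)$. Then
\[
\int_{\R^2}|\nabla v|^2\ge\frac{\pi j^2}{|\Omega|}\int_\Omega v^2 .
\]
If equality holds with $v\neq0$, then $\Omega$ is a disk up to a set of measure zero.
\end{lemma}

\begin{proof}
We may assume $v\ge0$. Let $v^\sharp$ be the Schwarz symmetrization of $v|_\Omega$, defined on the centered disk $\Omega^\sharp$ of area $|\Omega|$. Define $R$ and $\delta$ by
\[
\pi R(t)^2=|\{v>t\}\cap\Omega|,\qquad\delta(t)=\operatorname{Per}(\{v>t\})-2\pi R(t).
\]
The isoperimetric inequality gives $\delta\ge0$. Fix $c>0$ with $c^2<\pi j^2/|\Omega|$. The radial function $X(r)=cJ_1(cr)/J_0(cr)$ is bounded and increasing on $\Omega^\sharp$. It satisfies $X'+X/r=c^2+X^2$, and hence $X(r)\ge c^2r/2$. Since $\nabla v$ vanishes outside $\Omega$, the coarea formula gives
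\begin{align*}
\int|\nabla v|^2+\int_\Omega v^2X(R(v))^2&\ge\int2vX(R(v))|\nabla v|
=\int_0^\infty2tX(R)\,(2\pi R+\delta)\,dt\\
&\ge\int_{\Omega^\sharp}(c^2+X^2)(v^\sharp)^2+c^2\int_0^\infty tR\,\delta\,dt .
\end{align*}
As $R(v^\sharp(x))\le|x|$, the second integral on the left is at most $\int_{\Omega^\sharp}X^2(v^\sharp)^2$. We cancel these terms and let $c^2\to\pi j^2/|\Omega|$, to get
\[
\int|\nabla v|^2\ge\frac{\pi j^2}{|\Omega|}\Big(\int_\Omega v^2+\int_0^\infty tR\,\delta\,dt\Big).
\]
We have $R(t)>0$ for $0<t<\operatorname{ess\,sup}v$, since otherwise $\nabla(v-t)_+=0$. In the case of equality, $\delta(t)=0$ for almost every such $t$, so that $\{v>t\}$ is a disk contained in $\Omega$, up to a null set. The same then holds for $\{v>0\}$. Applying the inequality on this disk shows that its area is $|\Omega|$.
\end{proof}

\subsection{A one-dimensional inequality}

\begin{lemma}\label{hardy}
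Let $\Phi\in H^1_0(0,1)$ and $M=\max|\Phi|$. For $0<y<M$, let $[s_-(y),1-s_+(y)]$ be the smallest interval containing $\{|\Phi|\ge y\}$. Then
\[
\int_0^M4y^3\Big(\frac1{s_-(y)}+\frac1{s_+(y)}-2\Big)dy\le0.26\,\|\Phi'\|^4 .
\]
\end{lemma}

\begin{proof}
We may assume that $\Phi\ge0$ and $M=\Phi(s_*)=1$. Let $K(y)=y(1-y^2/2)^{-1/2}$. The Cauchy--Schwarz inequality on $(0,s_-(y))$ gives
\[
K(y)^2\le s_-(y)\int_{(0,s_*)\cap\{\Phi<y\}}K'(\Phi)^2\Phi'^2 .
\]
Setting $\rho=1-\Phi^2/2$ and $c=8/(3\sqrt3)$, we deduce
\[
\int_0^1\frac{4y^3}{s_-(y)}\,dy\le\int_0^{s_*}\Phi'^2K'(\Phi)^2\int_\Phi^1\frac{4y^3}{K(y)^2}\,dy\,ds
=\int_0^{s_*}\Phi'^2\,\frac{2\rho^2-\frac12}{\rho^3}\,ds\le c\int_0^{s_*}\Phi'^2 ,
\]
the fraction being largest at $\rho^2=3/4$. The same argument applies on $(s_*,1)$. The integral in the statement is thus at most $cX-2$, where $X=\|\Phi'\|^2\ge4$. Finally, $(cX-2)/X^2$ decreases on $[4,\infty)$ and $(4c-2)/16<0.26$.
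\end{proof}

\section{Link with the Stokes operator}\label{sec:stokes}

In this section we prove Theorem \ref{leray}. We build from $(u,\psi)$ a scalar function $v$, equal to the first Dirichlet eigenfunction when $(u,\psi)$ is the extremal pair of the disk, and we apply Lemma \ref{FK} to it.

\subsection{Radial profiles}

We work on the disk of radius $k$ and set
\[
\tau=\frac{j^2}{k^2},\qquad b=\frac{k^2}4=3.67049266\ldots,\qquad b_0=\frac{j^2}4=1.44579649\ldots,\qquad z=1-\frac{r^2}{k^2}.
\]
Radial functions are viewed as functions of $r\in[0,k]$ or of $z\in[0,1]$. A prime stands for $d/dr$ and a dot for $d/dz$, so that $d/dr=-\sqrt{(1-z)/b}\;d/dz$. Let
\[
f=\frac{2J_0(j\sqrt{1-z})}{jJ_1(j)},\qquad P=\frac{J_0(k\sqrt{1-z})-J_0(k)}{bJ_2(k)},\qquad Q=\dot P,
\]
and
\[
p=\sqrt b\,P,\qquad q=-p'=\sqrt{1-z}\;Q.
\]
Thus $f$ is the Dirichlet mode, $p$ is the buckling mode, and $q$ is a positive multiple of $J_1(r)$:
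\[
f''+f'/r+\tau f=0,\qquad q''+q'/r+(1-r^{-2})q=0 .
\]
By the formula $J_0(s\sqrt{1-z})=\sum_{n\ge0}(sz/2)^nJ_n(s)/n!$ (see \cite[\S10.23]{DLMF}), the functions $f,P,Q$ are entire in $z$ and have nonnegative Taylor coefficients. Moreover $f=z+z^2/2+\cdots$ and $Q=z+z^2+\cdots$, and the differential equations give the following recurrences for the coefficients:
\begin{equation}\label{rec}
f_{n+2}=\frac{(n+1)^2f_{n+1}-b_0f_n}{(n+1)(n+2)},\qquad Q_{n+2}=Q_{n+1}-\frac{b\,Q_n}{(n+1)(n+2)} .
\end{equation}

The two correction profiles of \cite{TZ,DSZ} read, in our notation,
\begin{equation}\label{defgh}
h=r\,(q'^2+q^2-f'^2-\tau f^2)-\frac{q^2}r,\qquad g=-r\,(h+qq'-ff').
\end{equation}
The differential equations yield
\[
(rh)'=2r(q^2-\tau f^2),\qquad\big(r(qq'-ff')\big)'=r(q'^2-f'^2-q^2+\tau f^2)+q^2/r,
\]
and therefore
\begin{equation}\label{idgh}
g'+h+\frac{2q^2}r=0,\qquad\frac{g'}r+h'=2(f'^2-q'^2).
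\end{equation}

Let $D=f^2-q^2=f^2-(1-z)Q^2$, which is $O(z^4)$. The function $g$ is entire in $z$. It vanishes at $r=0$, and also at $r=k$ because $f'(k)=q'(k)$. Hence $g=(1-z)\gamma$, with $\gamma$ entire and $\gamma(0)=0$. By \eqref{defgh} and \eqref{idgh}, $g-rg'=2q^2+rD'/2$. This means that
\begin{equation}\label{recgamma}
2(1-z)\dot\gamma-\gamma=R:=2Q^2-\dot D,\qquad\text{that is,}\qquad2(n+1)\gamma_{n+1}=(2n+1)\gamma_n+R_n .
\end{equation}
In particular $\gamma=O(z^3)$. We can thus define
\[
A_1=\frac D{z^4},\quad B_1=\frac{bP^2}{z^4},\quad A_2=\frac\gamma{z^3},\quad B_2=\frac{PQ}{z^3},\qquad
\zeta=\frac{A_1}{B_1},\quad\omega=\frac{A_2}{B_2}.
\]
With this notation,
\begin{equation}\label{ratios}
f^2=q^2+\zeta p^2,\qquad g=\sqrt{\frac{1-z}b}\;\omega\,pq=\frac\gamma{Q^2}\,q^2,\qquad h=-\frac{\gamma+\dot D}{2bPQ}\,pq,
\end{equation}
and the coefficients of $p^2$, $pq$ and $q^2$ in these formulae are smooth functions of $r\in[0,k]$. We finally set $S=q^2+pq'$.

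\subsection{Estimates on the profiles}

\begin{lemma}\label{num}
For $0\le z\le1$,
\begin{gather}
0.71\le\zeta\le0.78,\qquad-0.02\le\dot\zeta\le0.18,\qquad0<\omega\le0.67,\qquad|\dot\omega|\le0.37,\label{num1}\\
S\ge0.975\,P,\qquad f\le Q,\qquad(1-z/2)f\le z.\label{num2}
\end{gather}
\end{lemma}

\begin{proof}
\noindent{\bf Step 1.} \emph{The first coefficients.} From \eqref{rec} we get, to seven decimals,
\begin{align*}
(f_3,\dots,f_9)&=(.0923673,\ .0090339,\ .0005499,\ .0000229,\ .0000007,\ .0000000,\ .0000000),\\
(Q_3,\dots,Q_9)&=(.3882512,\ .0823768,\ .0111232,\ .0010444,\ .0000723,\ .0000038,\ .0000002).
\end{align*}
Multiplying the series and using \eqref{recgamma}, we find the following coefficients of $z^n$, each within $10^{-4}$:
\[
\begin{array}{c|ccccccc}
n&0&1&2&3&4&5&6\\\hline
A_1&.6582&.9457&.6222&.2517&.0709&.0149&.0024\\
B_1&.9176&1.2235&.7641&.2980&.0817&.0168&.0027\\
A_2&.3333&.4626&.2988&.1196&.0335&.0070&.0011\\
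B_2&.5000&.8333&.6245&.2841&.0890&.0206&.0037
\end{array}
\]

\noindent{\bf Step 2.} \emph{The tails.} On the complex disk $|z|\le10$, the functions $f,\dot f,P,Q,\dot Q$ are bounded by their values at $z=10$. These values are given by modified Bessel functions at $3j$ and $3k$, and are smaller than $330$, $125$, $7950$, $4850$ and $2700$ respectively. Since $R=Q^2-2f\dot f+2(1-z)Q\dot Q$, we obtain on this disk
\[
|D|\le2.6\cdot10^8,\qquad|bP^2|\le2.4\cdot10^8,\qquad|PQ|\le3.9\cdot10^7,\qquad|R|\le3.2\cdot10^8 .
\]
As $n\gamma_n\to0$, relation \eqref{recgamma} also gives $(2n+1)|\gamma_n|\le\sum_{i\ge n}|R_i|$. By the Cauchy estimates, the coefficients $c_n$ of each of $A_1,B_1,A_2,B_2$ satisfy $|c_n|\le4\cdot10^{4-n}$ for $n\ge7$. Therefore
\[
\sum_{n\ge7}|c_n|<0.0045,\qquad\sum_{n\ge7}n|c_n|<0.032 .
\]

\noindent{\bf Step 3.} \emph{Quotients.} If $C_n=c_0+\dots+c_n$, then $\sum c_nz^n=(1-z)\sum C_nz^n$ for $0\le z<1$. Hence, on $[0,1]$, a quotient of two series lies between the infimum and the supremum of the quotients of these partial sums, provided those of the denominator are positive. Steps 1 and 2 give the following quotients of partial sums, within $10^{-3}$ for $n\le5$:
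\[
\begin{array}{c|cccccc|c}
n&0&1&2&3&4&5&n\ge6\\\hline
A_1/B_1&.717&.749&.766&.774&.776&.776&[.77,\,.78]\\
\dot A_1/\dot B_1&.773&.796&.808&.813&.814&.815&[.79,\,.84]\\
\dot B_1/B_1&1.333&1.285&1.255&1.240&1.235&1.234&[1.21,\,1.25]\\
A_2/B_2&.667&.597&.559&.542&.535&.534&[.52,\,.54]\\
\dot A_2/\dot B_2&.555&.509&.484&.472&.468&.467&[.45,\,.49]\\
\dot B_2/B_2&1.667&1.562&1.499&1.468&1.456&1.453&[1.43,\,1.47]
\end{array}
\]
The six quotients thus take their values in
\[
[.71,.78],\quad[.77,.84],\quad[1.21,1.34],\quad[.52,.67],\quad[.45,.56],\quad[1.43,1.67]
\]
respectively. The derivative of $A_i/B_i$ equals $(\dot B_i/B_i)(\dot A_i/\dot B_i-A_i/B_i)$, and \eqref{num1} follows.

Next, we have $S=(1-z)(Q^2-P\dot Q)+PQ/2$. Using $\dot B_1/B_1-\dot B_2/B_2\ge-1/2$, we get
\begin{align*}
\frac SP&=(1-z)\,Q\Big(\frac1z+\frac{\dot B_1}{B_1}-\frac{\dot B_2}{B_2}\Big)+\frac Q2
\ge\frac Qz\Big(1-z+\frac{z^2}2\Big)\\
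&\ge\Big(1+z+\frac{z^2}3\Big)\Big(1-z+\frac{z^2}2\Big)\ge1-\frac{z^2(1-z)}6>0.975 .
\end{align*}
Finally, $f<1.61$ at $z=1$, so that $f/z\le1+z/2+0.11z^2$. This is at most $1+z\le Q/z$, and at most $(1-z/2)^{-1}$.
\end{proof}

The angle $\arctan(p/q)$ has derivative $-S/(p^2+q^2)$. This derivative is negative on $[0,k)$ and tends to $-1/2$ at $k$, so the angle is a $C^1$ diffeomorphism from $[0,k]$ onto $[0,\pi/2]$. Each pair $t,w>0$ can thus be written uniquely as
\[
t=Mp(r),\qquad w=Mq(r),\qquad M>0,\quad0<r<k.
\]
We define
\[
\cF(t,w)=Mf(r),\qquad\cG(t,w)=M^2g(r),\qquad\cH(t,w)=M^2h(r).
\]
By \eqref{ratios}, $\cF=\sqrt{w^2+\zeta t^2}$, and the functions $\zeta$, $\cG/w^2$ and $\cH/(tw)$ are homogeneous of degree zero and $C^1$ on the closed quadrant minus the origin. The key property is the following inequality between quadratic forms.

\begin{lemma}\label{metric}
On the quadrant $t,w>0$, we have
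\[
(d\cF)^2+\Big(\frac{d\cG}{2w}\Big)^2\le(dt)^2+(dw)^2 .
\]
\end{lemma}

\begin{proof}
We use the linear forms $X=dt$ and $Y=(t\,dw-w\,dt)/\cF=(MS/f)\,dr$. Let $\tilde t=\sqrt\zeta\,t$, so that $\cF^2=w^2+\tilde t^{\,2}$. Then
\[
d\tilde t=\sqrt\zeta\,X+e_1Y,\qquad\frac{\tilde t\,dw-w\,d\tilde t}{\cF}=e_0Y,
\]
where
\[
e_1=-\frac{\dot\zeta}{2\sqrt\zeta}\,\sqrt{1-z}\;f\,\frac PS,\qquad e_0=\sqrt\zeta-e_1\frac qf .
\]
Consequently $(d\cF)^2=(dw)^2+(\sqrt\zeta X+e_1Y)^2-e_0^2Y^2$. In the same way, differentiating $\cG=\sqrt{(1-z)/b}\;\omega\,tw$ gives $d\cG/(2w)=e_2X+e_3Y$, with
\[
e_2=\sqrt{\frac{1-z}b}\;\omega,\qquad
e_3=\frac1k\Big[\omega\,\frac fQ+\Big(\frac\omega2-(1-z)\dot\omega\Big)f\,\frac PS\Big].
\]
We must show that $(\sqrt\zeta X+e_1Y)^2+(e_2X+e_3Y)^2\le X^2+e_0^2Y^2$. By the Cauchy--Schwarz inequality, it suffices to prove that $e_0>0$ and
\begin{equation}\label{frob}
\zeta+e_2^2+\frac{e_1^2+e_3^2}{e_0^2}\le1 .
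\end{equation}
We apply Lemma \ref{num}, noting that $q\le f$, that $\sqrt{1-z}\le1-z/2$, and that $|\omega/2-(1-z)\dot\omega|\le0.705(1-z/2)$. This gives
\[
-0.11z\le e_1\le0.0122z,\qquad e_0\ge0.83,\qquad e_2^2\le0.123(1-z),\qquad|e_3|\le0.175+0.19z .
\]
The left-hand side of \eqref{frob} is therefore at most
\[
0.78+0.123(1-z)+\frac{(0.11z)^2+(0.175+0.19z)^2}{0.83^2}.
\]
This convex function of $z$ is smaller than $0.948$ at $z=0$ and smaller than $0.992$ at $z=1$.
\end{proof}

\subsection{The calibration}

\begin{lemma}\label{point}
Let $t\ge0$, $w>0$, and let $T,W,\xi,n\in\R^2$ with $|n|=1$. For a function $\mathcal K(t,w)$, write $\mathsf D\mathcal K=\mathcal K_tT+\mathcal K_wW$. Then
\begin{equation}\label{pointwise}
|W|^2+|\xi|^2+|T|^2+2w\,n\cdot T+\frac{\mathsf D\cG\cdot\xi}w+\Big(\mathsf D\cH+\frac{\cH}{w}\,\xi\Big)\cdot n\ \ge\ |\mathsf D\cF|^2-\tau\cF^2 .
\end{equation}
\end{lemma}

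\begin{proof}
By continuity we may assume $t>0$. Define vectors $\alpha,\beta,\eta$ by
\[
W=Mq'n+\alpha,\qquad\xi=\frac{Mq}r\,n+\beta,\qquad T=Mp'n+\eta=-wn+\eta,
\]
and set $\delta\mathcal K=\mathcal K_t\eta+\mathcal K_w\alpha$. Then $|T|^2+2w\,n\cdot T=|\eta|^2-w^2$, and
\[
\mathsf D\cF=Mf'n+\delta\cF,\qquad\mathsf D\cG=M^2g'n+\delta\cG,\qquad\mathsf D\cH=M^2h'n+\delta\cH .
\]
The difference of the two sides of \eqref{pointwise} is a polynomial of degree two in $(\alpha,\beta,\eta)$. Its constant term is
\[
M^2\Big(q'^2+\frac{q^2}{r^2}-q^2-f'^2+\tau f^2+\frac{g'}r+h'+\frac hr\Big),
\]
which vanishes by \eqref{defgh} and \eqref{idgh}. Its linear part is
\[
\frac Mq\Big(\frac{2q^2}r+g'+h\Big)\beta\cdot n+\Big(2Mq'\alpha-2Mf'\delta\cF+\frac{\delta\cG}r+\delta\cH\Big)\cdot n .
\]
The first bracket is zero by \eqref{idgh}. For the second, consider the linear form $2Mq'dw-2Mf'd\cF+d\cG/r+d\cH$. Its values on $\partial_M$ and $\partial_r$ are
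\[
2M\Big(qq'-ff'+\frac gr+h\Big)=0\qquad\text{and}\qquad M^2\Big(2q'^2-2f'^2+\frac{g'}r+h'\Big)=0,
\]
so that the second bracket vanishes too. What remains is
\[
|\alpha|^2+|\beta|^2+|\eta|^2-|\delta\cF|^2+\frac{\delta\cG\cdot\beta}w\ \ge\ |\alpha|^2+|\eta|^2-|\delta\cF|^2-\frac{|\delta\cG|^2}{4w^2}.
\]
This is nonnegative by Lemma \ref{metric}, applied to each Cartesian component.
\end{proof}

\begin{proof}[Proof of Theorem \ref{leray}]
By scaling we assume $|\Omega|=\pi k^2$. Rotating the values of $u$ by a right angle, we may replace $\nabla^\perp\psi$ with $\nabla\psi$. Let $t=|\psi|$ and $w=|u|$, and define
\[
v=\cF(t,w),\qquad U=\frac{\cG}{w^2}\,u,\qquad Z=-\frac{\cH}{tw}\,\psi u,
\]
with the value zero where $t=w=0$. The functions $v$ and $U$ are Lipschitz functions of $(\psi,u)$. The field $Z$ is a locally Lipschitz function of $(\psi,u)$, homogeneous of degree two. Hence $v\in\cP(\Omega)$, $U\in H^1(\R^2)^2$ and $Z\in W^{1,1}(\R^2)^2$. Integration by parts and density then show that
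\[
L:=\dv u\,\dv U-\operatorname{tr}(\nabla u\,\nabla U)+\dv Z
\]
has zero integral over $\R^2$. We claim that, almost everywhere,
\begin{equation}\label{ae}
|\nabla u|^2+|\nabla\psi|^2-2u\cdot\nabla\psi+L\ \ge\ |\nabla v|^2-\tau v^2\,\mathbf 1_{\{u\ne0\}} .
\end{equation}

Almost everywhere on $\{u=0\}$, we have $\nabla u=0$ and $\nabla Z=0$, so $L=0$. On this set $v=\sqrt\zeta\,|\psi|$, with $\zeta$ evaluated at $z=1$. Thus $|\nabla v|\le|\nabla\psi|$, and \eqref{ae} holds.

On $\{u\ne0\}$, let $n=-u/w$ where $\psi\ge0$ and $n=u/w$ where $\psi<0$, and let
\[
\xi=\frac{(\dv u)\,u-(u\cdot\nabla)u}{w}.
\]
If $u=w(\cos\theta,\sin\theta)$, then $\xi=-w\nabla^\perp\theta$. The chain rule gives, almost everywhere on this set,
\begin{gather*}
|\nabla u|^2=|\nabla w|^2+|\xi|^2,\qquad-u\cdot\nabla\psi=w\,n\cdot\nabla t,\\
\dv u\,\dv U-\operatorname{tr}(\nabla u\,\nabla U)=\frac{\nabla\cG\cdot\xi}w,\qquad\dv Z=\Big(\nabla\cH+\frac\cH w\,\xi\Big)\cdot n .
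\end{gather*}
For the last identity, note that $Z=\cH n$ and that both sides vanish a.e. on $\{\psi=0\}$. Now \eqref{ae} is Lemma \ref{point} with $T=\nabla t$ and $W=\nabla w$.

We integrate \eqref{ae} and use Lemma \ref{FK}, in which $\pi j^2/|\Omega|=\tau$:
\begin{equation}\label{integrated}
\|\nabla u\|^2+\|\nabla\psi\|^2-2\int u\cdot\nabla\psi\ \ge\ \int|\nabla v|^2-\tau\int_\Omega v^2\ \ge\ 0 .
\end{equation}
This holds for all real multiples of $\psi$, which proves the inequality. In the case of equality, the left-hand side of \eqref{integrated} vanishes for one of these multiples. Since $v\ge|u|$ is not zero, Lemma \ref{FK} shows that $\Omega$ is a disk.
\end{proof}

We deduce the Faber--Krahn inequality for the Stokes operator on planar sets of arbitrary topology.

\begin{corollary}\label{stokes}
Let $\Omega\subset\R^2$ be open with finite measure, and let $u\in H^1_0(\Omega)^2\setminus\{0\}$ satisfy $\dv u=0$. Then $|\Omega|\,\|\nabla u\|^2\ge\pi k^2\|u\|^2$, and equality forces $\Omega$ to be a disk up to a set of measure zero.
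\end{corollary}

\begin{proof}
Extended by zero, $u$ equals $\nabla^\perp\psi$ for some $\psi\in H^1_{loc}(\R^2)$. Since $u\in L^1$, the Sobolev inequality gives $\psi\in L^2(\R^2)$ after subtraction of a constant. Thus $\psi\in\cP(\Omega)$, and Theorem \ref{leray} applies.
\end{proof}

\section{Almost optimal domains}\label{sec:almost}

The aim of this section is the following result.

\begin{proposition}\label{eighty}
We have $I(80)=\pi k^2$.
\end{proposition}

Fix $a>0$ and $\sigma\in(0,1/2)$. Choose a smooth bounded connected domain $\Omega\subset\R^2$ such that
\begin{equation}\label{almost}
|\Omega|=1,\qquad(1-\sigma^2)\Lambda\le I(a),\qquad\text{where }\Lambda:=\Lambda_a(\Omega).
\end{equation}
In particular $\Lambda\le2\pi k^2$. Let $u\in C^\infty(\overline\Omega)^2$ be a first eigenfunction with $\|u\|=1$.

\subsection{Decomposition of the eigenfunction}

Let $\phi$ solve $\Delta\phi=\dv u$ in $\Omega$ with $\partial_n\phi=0$ on $\partial\Omega$. The field $u-\nabla\phi$, extended by zero, is divergence-free in $\R^2$. It therefore equals $\nabla^\perp\psi$ with $\psi\in\cP(\Omega)$, and it is orthogonal in $L^2(\Omega)^2$ to all gradients. Let $\nabla\varphi_0$ be the orthogonal projection of $\nabla\phi$ on the closed subspace $\nabla\cP(\Omega)$, with $\varphi_0\in\cP(\Omega)$, and let $\varphi=\phi-\varphi_0$. We obtain the orthogonal decomposition
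\begin{equation}\label{dec}
u=\nabla^\perp\psi+\nabla\varphi_0+\nabla\varphi\qquad\text{in }L^2(\Omega)^2 .
\end{equation}
We have $\|\nabla\psi\|^2=\int u\cdot\nabla^\perp\psi$ and $\|\nabla\varphi_0\|^2=-\int_\Omega\varphi_0\dv u$. Theorem \ref{leray} and Lemma \ref{FK} thus give
\begin{equation}\label{twoparts}
\|\nabla\psi\|^2\le\frac{\|\nabla u\|^2}{\pi k^2},\qquad\|\nabla\varphi_0\|^2\le\frac{\|\dv u\|^2}{\pi j^2}.
\end{equation}

Since $\nabla\varphi$ is orthogonal to $\nabla\cP(\Omega)$, the function $\varphi$ is harmonic and has zero flux through each component of $\partial\Omega$. It is smooth up to the boundary, because $\Delta\varphi_0=\dv u$ and $\varphi_0$ is locally constant on $\partial\Omega$.

\subsection{Estimate of the harmonic part}

We cut the domain along the level curves of $\varphi$, and use \eqref{almost} to see that cutting cannot be cheap. The tools are classical: the IMS localization formula, and Wirtinger's inequality on cross-cuts as in Carleman's method.

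\begin{lemma}\label{harm}
There is an absolute constant $C$ such that
\[
\|\nabla\varphi\|^2\le\Big(\frac{0.0325\,(1+a)}{1-\sigma}\Big)^{1/2}\|\dv u\|^2+C\sqrt\sigma .
\]
\end{lemma}

\begin{proof}
We may assume that $\varphi$ is not constant. Then $\nabla\varphi\neq0$ a.e., and $s(t)=|\{\varphi<t\}|$ is an increasing homeomorphism from $[\min\varphi,\max\varphi]$ onto $[0,1]$.

\medskip\noindent{\bf Step 1.} \emph{Level curves.} By Sard's theorem, for a.e. $t$ the set $\Sigma_t=\{\varphi=t\}$ is a finite union of smooth closed curves in $\Omega$ and of arcs with both ends on $\partial\Omega$, along which $\nabla\varphi\ne0$. There is in fact no closed curve. Indeed, the flux of $\nabla\varphi$ through such a curve would be nonzero, while it equals the sum of the fluxes through the enclosed components of $\partial\Omega$. Set
\[
\ell(t)=\int_{\Sigma_t}|\nabla\varphi|,\qquad e(t)=\int_{\Sigma_t}\frac{|\nabla u|^2}{|\nabla\varphi|},
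\]
so that $\int\ell\,dt=\|\nabla\varphi\|^2$ and $\int e\,dt=\|\nabla u\|^2\le\Lambda$. We parametrize each arc by the integral of $|\nabla\varphi|$ along it. The parameter runs over an interval of length at most $\ell(t)$, and $u$ vanishes at both ends. Wirtinger's inequality gives
\begin{equation}\label{wirt}
\int_{\Sigma_t}|u|^2|\nabla\varphi|\le\frac{\ell(t)^2e(t)}{\pi^2}.
\end{equation}

\medskip\noindent{\bf Step 2.} \emph{There is no long neck.} Let $\mathcal T=\{t:\sigma\le s(t)\le1-\sigma\}$. We claim that for $t_0<t_1$ in $\mathcal T$, with $s_i=s(t_i)$,
\begin{equation}\label{neck}
\int_{t_0}^{t_1}\frac{dt}{\ell^2e}\le\frac{1+a}{8(1-\sigma)\Lambda}\Big(\frac1{s_0}+\frac1{1-s_1}-2\Big).
\end{equation}
For a Lipschitz function $\chi$, testing the eigenvalue equation with $\chi^2u$ yields
\begin{equation}\label{ims}
E_a(\chi u)-\Lambda\|\chi u\|^2=\int_\Omega\big(|u|^2|\nabla\chi|^2+a(u\cdot\nabla\chi)^2\big)\le(1+a)\int_\Omega|u|^2|\nabla\chi|^2 .
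\end{equation}
Let $\varepsilon>0$ and $X=\int_{t_0}^{t_1}(\ell^2e+\varepsilon)^{-1}dt$. Let $\theta$ be the Lipschitz function equal to $0$ for $t\le t_0$ and to $\pi/2$ for $t\ge t_1$, with $\theta'=\frac\pi{2X}(\ell^2e+\varepsilon)^{-1}$ in between. Put $\chi_1=\cos\theta(\varphi)$ and $\chi_0=\sin\theta(\varphi)$. By the coarea formula and \eqref{wirt},
\[
\int_\Omega|u|^2|\nabla\chi_1|^2\le\frac1{\pi^2}\,\frac\pi{2X}\int_{t_0}^{t_1}\theta'\sin^2\theta\,dt=\frac1{8X},
\]
and the same bound holds for $\chi_0$.

The field $\chi_1u$ belongs to $H^1_0(\{\varphi<t_1\})^2$, so that $E_a(\chi_1u)\ge I(a)\|\chi_1u\|^2/s_1$. By \eqref{almost} and $1-s_1\ge\sigma$,
\[
\frac{I(a)}{s_1}-\Lambda\ge\Lambda\,\frac{1-s_1-\sigma^2}{s_1}\ge(1-\sigma)\Lambda\,\frac{1-s_1}{s_1}.
\]
We argue in the same way for $\chi_0u$ on $\{\varphi>t_0\}$, which has area $1-s_0$. Then \eqref{ims} gives
\[
(1-\sigma)\Lambda\|\chi_1u\|^2\le\frac{1+a}{8X}\,\frac{s_1}{1-s_1},\qquad
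(1-\sigma)\Lambda\|\chi_0u\|^2\le\frac{1+a}{8X}\,\frac{1-s_0}{s_0}.
\]
Adding these inequalities and letting $\varepsilon\to0$ proves \eqref{neck}.

\medskip\noindent{\bf Step 3.} \emph{The flux of $u$.} Define $\Phi$ on $[0,1]$ by
\[
\Phi(s(t))=\int_{\{\varphi<t\}}\dv u,\qquad\text{so that}\qquad\Phi(s(t))=\int_{\Sigma_t}u\cdot\frac{\nabla\varphi}{|\nabla\varphi|}\quad\text{for a.e. }t.
\]
We have $\Phi(0)=\Phi(1)=0$ and, for $t<t'$,
\[
|\Phi(s(t'))-\Phi(s(t))|^2\le(s(t')-s(t))\int_{\{t<\varphi<t'\}}(\dv u)^2.
\]
Hence $\Phi\in H^1_0(0,1)$ and $\|\Phi'\|\le\|\dv u\|$. By \eqref{dec} and the coarea formula, $\|\nabla\varphi\|^2=\int u\cdot\nabla\varphi=\int\Phi(s(t))\,dt$. Since also $\|\nabla\varphi\|^2=\int\ell\,dt$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{flux}
\|\nabla\varphi\|^2\le\int\frac{\Phi(s(t))^2}{\ell(t)}\,dt .
\end{equation}

The integrand is at most $\int_{\Sigma_t}|u|^2/|\nabla\varphi|$. By H\"older's and Ladyzhenskaya's inequalities, the levels $t\notin\mathcal T$ therefore contribute at most
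\[
\int_{\{\varphi\notin\mathcal T\}}|u|^2\le\sqrt{2\sigma}\,\|u\|_{L^4}^2\le C\sqrt\sigma .
\]
On $\mathcal T$, we use the layer cake formula, \eqref{neck} and Lemma \ref{hardy}:
\[
\int_{\mathcal T}\frac{\Phi(s(t))^4}{\ell^2e}\,dt
=\int_0^{\max|\Phi|}4y^3\int_{\{t\in\mathcal T:\,|\Phi(s(t))|\ge y\}}\frac{dt}{\ell^2e}\,dy
\le\frac{0.26\,(1+a)}{8(1-\sigma)\Lambda}\,\|\dv u\|^4 .
\]
Since $\int e\,dt\le\Lambda$, the Cauchy--Schwarz inequality yields
\[
\int_{\mathcal T}\frac{\Phi(s(t))^2}{\ell}\,dt\le\Big(\frac{0.26\,(1+a)}{8(1-\sigma)}\Big)^{1/2}\|\dv u\|^2 .
\]
We conclude by inserting these two bounds in \eqref{flux}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{eighty}]
Take $a=80$. By \eqref{dec}, \eqref{twoparts} and Lemma \ref{harm},
\[
\pi k^2=\pi k^2\|u\|^2\le\|\nabla u\|^2+\Big(\frac{k^2}{j^2}+9\pi k^2\sqrt{\frac{0.0325}{1-\sigma}}\,\Big)\|\dv u\|^2+\pi k^2C\sqrt\sigma .
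\]
As $\sigma\to0$, the bracket tends to a number smaller than $2.6+74.9<80$. For small $\sigma$, the right-hand side is thus at most
\[
\Lambda+\pi k^2C\sqrt\sigma\le\frac{I(80)}{1-\sigma^2}+\pi k^2C\sqrt\sigma.
\]
Letting $\sigma\to0$ gives $I(80)\ge\pi k^2$. The reverse inequality follows from \eqref{rot}.
\end{proof}

\section{The case of the disk and of the ball}\label{sec:disk}

\subsection{First order arguments}

The next proposition contains Theorem \ref{ball}. The idea of testing the first order condition on a multiple eigenvalue comes from \cite{HMP} and \cite[Section 5.2]{HLP}, where the planar statement appears. We treat all dimensions and all angular modes together.

\begin{proposition}\label{first}
Let $N\ge2$ and $a>0$. If $\B$ minimizes $|\Omega|^{2/N}\Lambda_a(\Omega)$ among its small smooth deformations, then $N=2$ and $\Lambda_a(\B)=k^2$.
\end{proposition}

\begin{proof}
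Let $\Lambda=\Lambda_a(\B)$, let $\mathcal E$ be the first eigenspace, and write $r=|x|$ and $n=x/r$.

\medskip\noindent{\bf Step 1.} \emph{The optimality condition.} Let $u\in\mathcal E$ with $\|u\|=1$, and let $V$ be a smooth vector field. By Hadamard's formula, the Rayleigh quotient of $u\circ(\mathrm{Id}+\varepsilon V)^{-1}$ on $(\mathrm{Id}+\varepsilon V)\B$ has derivative $-\int_{\partial\B}(|\partial_nu|^2+a(\dv u)^2)\,V\cdot n$ at $\varepsilon=0$. Its product with $|(\mathrm{Id}+\varepsilon V)\B|^{2/N}$ is minimal at $\varepsilon=0$. Hence
\begin{equation}\label{opt}
|\partial_nu|^2+a(\dv u)^2=\frac{2\Lambda}{N|\B|}\,\|u\|^2\quad\text{on }\partial\B,\qquad\text{for every }u\in\mathcal E .
\end{equation}
Since $\dv u=\partial_nu\cdot n$ on $\partial\B$, the map $u\mapsto\partial_nu(x_0)$ is injective on $\mathcal E$ for each $x_0\in\partial\B$. In particular $\dim\mathcal E\le N$.

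If $N\ge3$, the normal derivative of the rotational mode vanishes at $(0,\dots,0,1)$, so this mode is not in $\mathcal E$. In view of \eqref{rot}, it remains to exclude the case $\Lambda<j_{N/2,1}^2$ for every $N\ge2$. We assume this inequality and set
\[
\kappa_1=\sqrt{\Lambda/(1+a)},\qquad\kappa_2=\sqrt\Lambda,\qquad\text{so that}\quad0<\kappa_1<\kappa_2<j_{N/2,1}.
\]

\medskip\noindent{\bf Step 2.} \emph{The form of the eigenfunctions.} Let $Z_l(s)=s^{1-N/2}J_{N/2-1+l}(s)$, which satisfies $Z_l'-lZ_l/s=-Z_{l+1}$. A divergence-free element of $\mathcal E$ solves $-\Delta u=\Lambda u$, with $\Lambda$ below the second Dirichlet eigenvalue. It is then a constant vector times the first Dirichlet eigenfunction, and $\dv u=0$ forces $u=0$.

Thus $\dv$ is injective on $\mathcal E$. Its image is an $O(N)$-invariant space of solutions of $-\Delta v=\kappa_1^2v$. For some $l$, it therefore contains $Z_l(\kappa_1r)Y$ for all spherical harmonics $Y$ of degree $l$.

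If $l=0$, the corresponding $u$ is $O(N)$-invariant, hence a radial gradient field. Its components are then odd Dirichlet eigenfunctions with eigenvalue $\kappa_1^2<j_{N/2,1}^2$, which is impossible. So $l\ge1$, and $\dim\mathcal E\le N$ forces $l=1$ when $N\ge3$. We take $Y=x_1/r$ if $N\ge3$ and $Y=\cos l\theta$ if $N=2$. In both cases, the field $\Theta=l^{-1}\nabla_{\mathbb S^{N-1}}Y$ satisfies $Y^2+|\Theta|^2=1$. By equivariance, the corresponding eigenfunction has the form $u=c_1(r)Yn+c_2(r)\Theta$.

The two fields
\[
u_1=\kappa_1^{-1}\nabla\big(Z_l(\kappa_1r)Y\big),\qquad
u_2=Z_{l-1}(\kappa_2r)(Yn+\Theta)-\kappa_2^{-1}\nabla\big(Z_l(\kappa_2r)Y\big)
\]
have this form and solve the Lam\'e equation with eigenvalue $\Lambda$. They satisfy $\dv u_1=-\kappa_1Z_l(\kappa_1r)Y$ and $\dv u_2=0$. For a suitable $\alpha\ne0$, the field $u-\alpha u_1$ is thus divergence-free and solves $-\Delta v=\kappa_2^2v$. The smooth solutions of this equation with the above form make a space of dimension two, since the components of $Yn+\Theta$ and of $(l+N-2)Yn-l\Theta$ are spherical harmonics of degrees $l-1$ and $l+1$. The divergence-free ones are the multiples of $u_2$. Hence $u=\alpha u_1+\beta u_2$ for some $\beta$.

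\medskip\noindent{\bf Step 3.} \emph{Contradiction.} The coefficients of $Yn$ and of $\Theta$ in $u$ vanish at $r=1$. Taking their difference gives
\begin{equation}\label{dir}
\alpha Z_{l+1}(\kappa_1)=\beta Z_{l+1}(\kappa_2).
\end{equation}
On $\partial\B$, the normal part of $\partial_nu$ is $(\dv u)n$ and its tangential part is $(\nabla u-\nabla u^T)n$. Therefore
\[
\partial_nu=-\alpha\kappa_1Z_l(\kappa_1)\,Yn-\beta\kappa_2Z_l(\kappa_2)\,\Theta .
\]
Since $(1+a)\kappa_1^2=\kappa_2^2$ and $|\Theta|^2=1-Y^2$, condition \eqref{opt} yields $|\alpha|Z_l(\kappa_1)=|\beta|Z_l(\kappa_2)$. Together with \eqref{dir}, this shows that $|Z_{l+1}/Z_l|$ takes the same value at $\kappa_1$ and $\kappa_2$. However, with $m=N/2-1+l\ge N/2$, the function
\[
\frac{Z_{l+1}(s)}{Z_l(s)}=\frac{J_{m+1}(s)}{J_m(s)}=\sum_{i\ge1}\frac{2s}{j_{m,i}^2-s^2}
\]
is positive and strictly increasing on $(0,j_{N/2,1})$. This is a contradiction.
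\end{proof}

\subsection{An explicit ellipse}

Ellipses were examined numerically in \cite[Section 6.3]{HLP}. A polynomial test field gives a rigorous bound at $\nu=0.41$, that is, $a=50/9$.

\begin{lemma}\label{ellipse}
We have $I(50/9)<\pi k^2$.
\end{lemma}

\begin{proof}
Let $X=\sqrt{2/5}\,x_1$, $Y=\sqrt{5/2}\,x_2$ and $\rho=1-X^2-Y^2$. On the ellipse $\{\rho>0\}$, which has area $\pi$, we take
\[
u_1=\rho+\rho^2,\qquad u_2=\tfrac12XY\rho .
\]
Integration in polar coordinates gives
\begin{gather*}
\int(\partial_Xu_1)^2=\int(\partial_Yu_1)^2=3\pi,\qquad\int(\partial_Xu_2)^2=\int(\partial_Yu_2)^2=\frac\pi{64},\\
\int\partial_Xu_1\,\partial_Yu_2=-\frac\pi{24},\qquad\|u\|^2=\frac{31\pi}{30}+\frac\pi{960}=\frac{331\pi}{320}.
\end{gather*}
Hence
\[
\frac{E_a(u)}\pi=3\Big(\frac{2(1+a)}5+\frac52\Big)+\frac1{64}\Big(\frac25+\frac{5(1+a)}2\Big)-\frac a{12}.
\]
For $a=50/9$, we obtain $E_a(u)/\|u\|^2=262069/17874<14.67$, whereas $k^2>14.68$.
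\end{proof}

\subsection{Proof of Theorem \ref{main}}

The function $I$ is continuous, nondecreasing and bounded by $\pi k^2$. By Proposition \ref{eighty} and Lemma \ref{ellipse},
\[
\{a>0:\ I(a)=\pi k^2\}=[\hat a,\infty)\qquad\text{with}\quad\frac{50}9<\hat a\le80 .
\]
We set $\hat\nu=\frac12(1-1/\hat a)$, so that $0.41<\hat\nu\le79/160$.

If $a\ge\hat a$, then $\pi k^2=I(a)\le\pi\Lambda_a(\B)\le\pi k^2$. This gives the inequality, and equality for disks.

Let $a>\hat a$, suppose that $|\Omega|\Lambda_a(\Omega)=\pi k^2$, and let $u$ be a first eigenfunction of $\Omega$. Then
\[
\frac{\pi k^2}{|\Omega|}\|u\|^2\le E_{\hat a}(u)=E_a(u)-(a-\hat a)\|\dv u\|^2=\frac{\pi k^2}{|\Omega|}\|u\|^2-(a-\hat a)\|\dv u\|^2 .
\]
Hence $\dv u=0$, and $u$ realizes equality in Corollary \ref{stokes}. Thus $\Omega$ is a disk up to a set of measure zero.

Finally, if the disk is a minimizer for some $a$, Proposition \ref{first} gives $I(a)=\pi\Lambda_a(\B)=\pi k^2$, that is, $a\ge\hat a$. \qed

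\section{Conclusion}

Theorems \ref{main} and \ref{ball} show that the ball solves \eqref{pb} exactly when $N=2$ and $\nu\ge\hat\nu$. The answer is the same in the quasi-open class of \cite{HLP}, since a quasi-open set is contained in open sets of arbitrarily close measure.

We have not determined the exact value of $\hat\nu$, nor whether the disk is the only minimizer at $\nu=\hat\nu$. We expect $\hat\nu$ to be much closer to $0.41$ than to our upper bound, because the cut-off functions in \eqref{ims} create divergence, which is paid for at the full price $a$. We also expect that a second, elongated minimizer coexists with the disk at the threshold.

\end{document}
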